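\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}{Corollary}[theorem]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Po}{\cP^n_{\scriptscriptstyle (0)}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sln}{\operatorname{SL}(n)}
\newcommand{\gln}{\operatorname{GL}(n)}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\act}[1]{\langle #1\rangle}

\begin{document}

\title[SL$(n)$ invariant valuations]{SL$(n)$ invariant valuations on polytopes\\ with the origin in the interior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All $\sln$ invariant valuations on convex polytopes in $\R^n$ with the origin in the interior are determined, for every $n\ge2$, with no regularity assumption and with values in any abelian group. Besides the Euler characteristic, volume and polar volume, exactly one further invariant occurs. It takes values in the Milnor $K$-theory of $\R$. The associated equidecomposability problem is also solved.
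\end{abstract}

\maketitle

\section{Introduction}

Dehn's solution of Hilbert's third problem showed that polytopes can have additive invariants which disappear as soon as continuity is required. We show that the same happens for the special linear group, $\sln$, and we find all such invariants. A map $\Psi$ from a family of sets to an abelian group is a {\em valuation} if
\begin{equation}\label{valu}
\Psi(P)+\Psi(Q)=\Psi(P\cup Q)+\Psi(P\cap Q)
\end{equation}
holds whenever all four sets belong to the family. Unless stated otherwise, $n\ge2$.

Ludwig \& Reitzner \cite{LR} classified the real valued $\sln$ invariant valuations on all convex polytopes, and on the family $\cP^n_0$ of those containing the origin, assuming no regularity. For vector and tensor analogues, see \cite{ZM,ZC}. Here we only require the valuation to be defined on the family $\Po$ of convex polytopes with the origin in the interior. Cuts through the origin, on which the proof in \cite{LR} rests, are then unavailable. In addition to the Euler characteristic $V_0=1$ and the volume $V_n$, there is now the volume $V_n^*(P)=V_n(P^*)$ of the polar polytope
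$$P^*=\{y\in\R^n: x\cdot y\le1\text{ for all }x\in P\}.$$
Building on work of Ludwig \cite{L02}, Haberl \& Parapatits \cite{HP1,HP2} proved that these three functionals span the Borel measurable $\sln$ invariant valuations on $\Po$. The classification without measurability is stated as an open problem in \cite[Section 2.1]{Lsurvey}.

This paper solves that problem. In view of \cite{LR}, one might expect only constants and additive functions of $V_n$ and $V_n^*$. This is false in every dimension.

To describe the missing invariant, let $K_n$ be the abelian group generated by symbols $\{a_1,\dots,a_n\}$ with $a_1,\dots,a_n>0$, subject to
\begin{align*}
\{\dots,ab,\dots\}&=\{\dots,a,\dots\}+\{\dots,b,\dots\},\\
\{a_1,\dots,a_n\}&=0\quad\text{if $a_i=a_j$ or $a_i+a_j=1$ for some $i\ne j$}.
\end{align*}
This is Milnor's group $K_n^M(\R)$ modulo its element $\{-1,\dots,-1\}$ of order two (see \cite{Milnor}). For non-zero entries of any sign, put $\{a_1,\dots,a_n\}=\{|a_1|,\dots,|a_n|\}$.

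Call an $n$-dimensional convex polytope in $\R^n$ {\em admissible} if none of its facet hyperplanes contains the origin. For an admissible simplex $T$ with vertices $v_0,\dots,v_n$, the barycentric coordinates $\lambda_0,\dots,\lambda_n$ of the origin are non-zero, and we set
\begin{equation}\label{kappa}
\kappa(T)=\sgn\det(v_1-v_0,\dots,v_n-v_0)\,\Big\{\frac{\lambda_0}{\lambda_1},\dots,\frac{\lambda_0}{\lambda_n}\Big\}\in K_n.
\end{equation}
For $P\in\Po$, let $\kappa(P)$ be the sum of these values over a triangulation of $P$ into admissible simplices. We will see that such triangulations exist and that they all give the same sum.

\begin{theorem}\label{th:1}
Let $A$ be an abelian group. A map $\Psi:\Po\to A$ is an $\sln$ invariant valuation if and only if there are $c_0\in A$, additive maps $\psi,\phi:\R\to A$ and a homomorphism $\chi:K_n\to A$ such that
$$\Psi(P)=c_0+\psi\big(V_n(P)\big)+\phi\big(V_n(P^*)\big)+\chi\big(\kappa(P)\big)$$
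for all $P\in\Po$. Moreover, $\Psi$ determines $c_0,\psi,\phi$ and $\chi$.
\end{theorem}

For $A=\R$, the valuations of \cite{LR} restrict to exactly those with $\phi=0$ and $\chi=0$. The last term cannot be dropped even for $A=\R$. The cross-polytope $Q(a,b)$ with vertices $a_ie_i$ and $-b_ie_i$, where $a,b\in(0,\infty)^n$, has
\begin{equation}\label{cross}
\kappa\big(Q(a,b)\big)=\{a_1/b_1,\dots,a_n/b_n\},
\end{equation}
and any derivations $D_1,\dots,D_n$ of the field $\R$ define a homomorphism
\begin{equation}\label{deriv}
\chi\{a_1,\dots,a_n\}=\det\big(D_i(a_j)/a_j\big)_{i,j}.
\end{equation}

\begin{corol}\label{co:a}
The valuations $\Po\to A$ that are invariant under all linear maps of positive determinant are the maps $c_0+\chi\circ\kappa$. For $A=\R$, some of them are not constant.
\end{corol}

The expected classification becomes true once a reflection is added to the group.

\begin{corol}\label{co:b}
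The valuations $\Po\to A$ that are invariant under all linear maps of determinant $\pm1$ are the maps $c_0+\psi\circ V_n+\phi\circ V_n^*$ with $\psi,\phi$ additive.
\end{corol}

We also recover the theorem of Haberl \& Parapatits, which is not used in our proof. Measurability is only needed on cross-polytopes.

\begin{corol}\label{co:c}
If $\Psi:\Po\to\R$ is an $\sln$ invariant valuation and the function $(a,b)\mapsto\Psi(Q(a,b))$ is Borel measurable, then $\Psi$ is a linear combination of $V_0$, $V_n$ and $V_n^*$.
\end{corol}

Our second theorem answers the analogue of Hilbert's third problem in this setting. We call $P,Q\in\Po$ {\em equidecomposable} if they have dissections into admissible polytopes $P_1,\dots,P_m$ and $g_1P_1,\dots,g_mP_m$, respectively, with $g_i\in\sln$.

\begin{theorem}\label{th:2}
Polytopes $P,Q\in\Po$ are equidecomposable if and only if
$$V_n(P)=V_n(Q),\qquad V_n(P^*)=V_n(Q^*),\qquad \kappa(P)=\kappa(Q).$$
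\end{theorem}

Several ideas in the proofs come from earlier work. Reducing to double pyramids and obtaining additive functions from shears goes back to \cite{L02,HP1,HP2}. Suslin \cite{Suslin} attached Milnor symbols to $n+1$ vectors in general position when studying the homology of $\gln$. Separating components by the action of the determinant is modelled on Hutchinson \& Tao \cite{HT}, and Lemma~\ref{le:quot} adapts standard computations in Milnor--Witt $K$-theory (cf.\ Schlichting \cite{Schl}). No theorem from $K$-theory is needed. The cancellation step for Theorem~\ref{th:2} follows Zylev (see \cite{Sah}).

\section{Notation and Preliminaries}\label{tools}

The standard basis of $\R^n$ is $e_1,\dots,e_n$, and $\R^{n-1}$ is identified with $e_n^\perp$. Square brackets denote convex hulls. Polytopes are convex, and the members of a dissection have disjoint interiors. Functions that agree almost everywhere are identified.

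For $n\ge1$, let $\cF^n$ be the group generated by the indicator functions $\one_P$ of all polytopes in $\R^n$, and let $\cD^n$ be the subgroup generated by those with $P\in\Po$. We let $\gln$ act on both groups by
$$g\cdot f=\sgn(\det g)\,f\circ g^{-1}.$$
The functions
$$\Delta(v_1,\dots,v_n)=\sgn\det(v_1,\dots,v_n)\,\one_{[0,v_1,\dots,v_n]}$$
are alternating in the $v_i$, and $g\cdot\Delta(v_1,\dots,v_n)=\Delta(gv_1,\dots,gv_n)$.

Put $H_u=\{x:u\cdot x\le1\}$ for $u\in\R^n$. The indicator function of an admissible polytope is a product of $\one_Q$, for a large $Q\in\Po$, and of factors $\one_{H_u}$ or $1-\one_{H_u}$. Expanding the product shows that it lies in $\cD^n$. Every $P\in\Po$ has a triangulation into admissible simplices: triangulate its boundary and take cones from an interior point that avoids the linear hulls of the $(n-2)$-dimensional simplices. Hence {\em $\cD^n$ is generated by the indicator functions of admissible simplices}.

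To {\em bisect} a simplex is to cut it in two by the hyperplane through an inner point of an edge and the vertices not on that edge. We use the following result of Ludwig \& Reitzner.

\begin{lemma}[\cite{LRmoves}]\label{le:moves}
Any two triangulations of an $n$-dimensional polytope are connected by a finite sequence of dissections into simplices in which each step is the bisection of one simplex or the reverse of this.
\end{lemma}

We also need an extension theorem of the type proved by Groemer \cite{Groemer}. Since arbitrary hyperplane cuts are not allowed in $\Po$, we give a proof.

\begin{lemma}\label{le:ext}
For every valuation $\Psi:\Po\to A$, there is a unique homomorphism $\cD^n\to A$ that maps $\one_P$ to $\Psi(P)$ for all $P\in\Po$.
\end{lemma}

\begin{proof}
Define $(\delta_u\Psi)(P)=\Psi(P)-\Psi(P\cap H_u)$. The operators $\delta_u$ commute and map valuations on $\Po$ to valuations on $\Po$. We claim that, for every valuation $\Psi$,
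\begin{equation}\label{cover}
(\delta_{u_1}\cdots\delta_{u_k}\Psi)(P)=0\quad\text{if}\quad P\subseteq H_{u_1}\cup\dots\cup H_{u_k}.
\end{equation}
This is clear for $k=1$. Let $k\ge2$. By the minimax theorem, $P\subseteq H_u$ for some $u\in[u_1,\dots,u_k]$. Choose $w\in[u_1,u_2]$ with $u\in[w,u_3,\dots,u_k]$, so that
$$P\subseteq H_w\cup H_{u_3}\cup\dots\cup H_{u_k}.$$
Since $H_w\subseteq H_{u_1}\cup H_{u_2}$, equation \eqref{valu} shows that $\Psi'=\delta_{u_1}\delta_{u_2}\Psi$ vanishes on polytopes contained in $H_w$. Thus $\Psi'=\delta_w\Psi'$. The induction hypothesis, applied to $\Psi'$ and $w,u_3,\dots,u_k$, gives \eqref{cover}.

Now suppose that $\sum_jm_j\one_{P_j}=0$ with $m_j\in\Z$ and $P_j\in\Po$. Choose $Q\in\Po$, vectors $u_1,\dots,u_N$ and index sets $I_j$ with $P_j=Q\cap\bigcap_{i\in I_j}H_{u_i}$. For $J\subseteq\{1,\dots,N\}$, set
$$Q_J=Q\cap\bigcap_{i\notin J}H_{u_i},\qquad Z_J=Q_J\setminus\bigcup_{i\in J}H_{u_i},\qquad \gamma_J=\Big(\prod_{i\in J}\delta_{u_i}\Psi\Big)(Q_J).$$
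Inserting $1=\delta_{u_i}+(1-\delta_{u_i})$ for all $i\notin I_j$ gives $\Psi(P_j)=\sum_{J\cap I_j=\emptyset}\gamma_J$. Therefore
$$\sum_jm_j\Psi(P_j)=\sum_J\Big(\sum_{j:\,I_j\cap J=\emptyset}m_j\Big)\gamma_J.$$
If $Z_J$ is empty, then $\gamma_J=0$ by \eqref{cover}. Otherwise $Z_J$ has positive volume, being relatively open in $Q_J$. The inner sum is then the value of $\sum_jm_j\one_{P_j}$ on $Z_J$, which is zero. So $\sum_jm_j\Psi(P_j)=0$.
\end{proof}

In particular, $V_0,V_n$ and $V_n^*$ are homomorphisms on $\cD^n$, and $V_0(f)$ is the value of $f$ near the origin. If $P,Q,P\cup Q\in\Po$, then $(P\cup Q)^*=P^*\cap Q^*$ and $(P\cap Q)^*=P^*\cup Q^*$. So $P\mapsto\one_{P^*}$ is a valuation. It induces an involution $f\mapsto f^*$ of $\cD^n$ with $(g\cdot f)^*=g^{-\top}\cdot f^*$.

Finally, we record two properties of symbols. They are antisymmetric, since they are additive in each entry and vanish if two entries agree. They also vanish if two entries of arbitrary sign add up to $1$, since for $a>1$
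$$\{a,a-1,\dots\}=\{a,a,\dots\}-\{1/a,1-1/a,\dots\}=0.$$

\section{Proof of Theorem \ref{th:1}}

We begin by showing that $\kappa$ is a well defined $\sln$ invariant valuation. This proves the `if' part of the theorem.

\begin{lemma}\label{le:kappa}
There is a homomorphism $\kappa:\cF^n\to K_n$ that is given by \eqref{kappa} on admissible simplices. It satisfies $\kappa(g\cdot f)=\kappa(f)$ for $f\in\cD^n$ and $g\in\gln$, and
\begin{equation}\label{kdelta}
\kappa\big(\Delta(a_1e_1,\dots,a_ne_n)\big)=\{a_1,\dots,a_n\}\quad\text{for }a_1,\dots,a_n\ne0.
\end{equation}
\end{lemma}

\begin{proof}
For a non-zero affine function $\ell(x)=c_0+c_1x_1+\dots+c_nx_n$, let $\hat\ell$ be the first non-zero number among $c_0,\dots,c_n$. Let $T=[v_0,\dots,v_n]$ be any $n$-dimensional simplex. In this proof, $\lambda_0,\dots,\lambda_n$ denote its barycentric coordinates as affine functions on $\R^n$, and $\epsilon=\sgn\det(v_1-v_0,\dots,v_n-v_0)$. Set
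$$\kappa(T)=\epsilon\,\{\hat\lambda_0/\hat\lambda_1,\dots,\hat\lambda_0/\hat\lambda_n\}
=\epsilon\sum_{i=0}^n(-1)^{n+i}\{\hat\lambda_0,\dots,\hat\lambda_{i-1},\hat\lambda_{i+1},\dots,\hat\lambda_n\}.$$
Both $\epsilon$ and the sum are alternating in the vertices, so their order is irrelevant. For admissible $T$, we have $\hat\lambda_i=\lambda_i(0)$ and recover \eqref{kappa}.

Let $s=\lambda_0+\lambda_1$. We claim that a symbol vanishes if it contains both entries $y=\hat\lambda_0/\hat\lambda_1$ and $z=\hat\lambda_0/\hat s$. If the first non-zero coefficients of $\lambda_0$ and $\lambda_1$ are in different positions, then $z=1$ or $z=y$. If they are in the same position and cancel, then $y=-1$. In the remaining case, $\hat s=\hat\lambda_0+\hat\lambda_1$ and $y=z/(1-z)$. This proves the claim, and hence
\begin{equation}\label{ks}
\kappa(T)=\epsilon\,\{\hat\lambda_0/\hat\lambda_1,\hat s/\hat\lambda_2,\dots,\hat s/\hat\lambda_n\}.
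\end{equation}

Bisect $T$ at $w=(1-t)v_0+tv_1$ into
$$T'=[v_0,w,v_2,\dots,v_n]\quad\text{and}\quad T''=[w,v_1,v_2,\dots,v_n].$$
Put $\mu=t\lambda_0-(1-t)\lambda_1$. The first two barycentric coordinates are $\mu/t$ and $\lambda_1/t$ for $T'$, and they are $\lambda_0/(1-t)$ and $-\mu/(1-t)$ for $T''$. Their sum $s$, the other coordinates and $\epsilon$ are the same as for $T$. So in \eqref{ks} only the first entry changes, to $\hat\mu/\hat\lambda_1$ and $-\hat\lambda_0/\hat\mu$, respectively. Thus $\kappa(T)=\kappa(T')+\kappa(T'')$.

By Lemma~\ref{le:moves}, summing over a triangulation defines $\kappa$ on all $n$-dimensional polytopes. Finitely many polytopes can be triangulated as subcomplexes of a single complex, so $\kappa$ respects all linear relations between their indicator functions. The invariance on $\cD^n$ only has to be checked on admissible simplices, where it is clear from \eqref{kappa}. Finally, $[0,a_1e_1,\dots,a_ne_n]$ has $\hat\lambda_0=1$ and $\hat\lambda_i=1/a_i$, which gives \eqref{kdelta}.
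\end{proof}

Formula \eqref{cross} follows by applying \eqref{kdelta} in each orthant.

For $n\ge1$, let $M_n$ be the quotient of $\cD^n$ by the subgroup generated by all $g\cdot f-f$ with $g\in\sln$ and $f\in\cD^n$. We use the same notation for a function and its class. By Lemma~\ref{le:ext}, the $\sln$ invariant valuations $\Po\to A$ correspond to the homomorphisms $M_n\to A$. It therefore remains to prove that, for $n\ge2$,
\begin{equation}\label{iso}
(V_0,V_n,V_n^*,\kappa):M_n\to\Z\oplus\R\oplus\R\oplus K_n\quad\text{is an isomorphism.}
\end{equation}

The action of $g\in\gln$ on $M_n$ depends only on $t=\det g$, and we denote it by $\act t$. So $M_n$ is a module over the integral group ring $R$ of the multiplicative group $\R\setminus\{0\}$. Applying $\act t$ multiplies $V_0,V_n,V_n^*$ and $\kappa$ by $\sgn t$, $t$, $1/t$ and $1$, respectively.

Define surjective ring homomorphisms $\varepsilon_\pm:R\to\R$ by $\varepsilon_\pm\act t=t^{\pm1}$, and set
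$$M_n^\pm=\{z\in M_n: rz=0\text{ for all }r\in\ker\varepsilon_\pm\}.$$
These are submodules, and $\varepsilon_\pm$ makes $M_n^\pm$ a real vector space. Since $\act{2^{\pm1}}z=2z$ for $z\in M_n^\pm$, we see that
\begin{equation}\label{vanish}
V_0,\ \kappa,\ V_n^*\text{ vanish on }M_n^+,\qquad V_0,\ \kappa,\ V_n\text{ vanish on }M_n^-.
\end{equation}
The element $\rho=\act{1/3}(2\act2-1)$ has $\varepsilon_+(\rho)=1$ and $\varepsilon_-(\rho)=0$. It acts as the identity on $M_n^+$ and as zero on $M_n^-$.

We first study double pyramids. Let $p\in\R^n$ have last coordinate $p_n\ne0$. Define a homomorphism $C_p:\cF^{n-1}\to\cF^n$ by
$$(C_pf)\big((1-s)x+sp\big)=\sgn(p_n)f(x)\quad\text{for }x\in\R^{n-1},\ 0<s<1,$$
and by $C_pf=0$ elsewhere. Then
$$C_p\one_B=\sgn(p_n)\one_{[B,p]},\qquad C_p\Delta(v_1,\dots,v_{n-1})=\Delta(v_1,\dots,v_{n-1},p).$$
If $g\in\gln$ preserves $\R^{n-1}$ and restricts to $h$ there, then $g\cdot C_pf=C_{gp}(h\cdot f)$.

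\begin{lemma}\label{le:shear}
For $f\in\cD^{n-1}$ and $p,q\notin\R^{n-1}$, we have $(C_p-C_q)f\in\cD^n$. In $M_n$,
$$(C_p-C_q)f\equiv(C_{p_ne_n}-C_{q_ne_n})f\pmod{M_n^-}.$$
\end{lemma}

\begin{proof}
We may assume that $f=\one_B$ with $B\in\cP^{n-1}_{\scriptscriptstyle(0)}$. If $r$ is close to the origin and strictly separated from $p$ by $\R^{n-1}$, then $[p,r]$ meets $B$. Hence $(C_p-C_r)f=\pm\one_{[B,p,r]}\in\cD^n$. If $p$ and $q$ lie on the same side of $\R^{n-1}$, use the same $r$ for both and subtract. Otherwise, add $(C_r-C_q)f$, which lies in $\cD^n$ by the previous case. This proves the first assertion.

For $x\in\R^{n-1}$, let $\beta(x)\in M_n$ be the class of $(C_{e_n+x}-C_{e_n})f$. Consider the shear that fixes $\R^{n-1}$ pointwise and maps $e_n$ to $e_n+x$. Applied to $\beta(y)$, it gives $\beta(y)=\beta(x+y)-\beta(x)$, so $\beta$ is additive. It also shows that $(C_{te_n}-C_{e_n})f$ and $(C_{t(e_n+x)}-C_{e_n+x})f$ have the same class. Therefore
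\begin{equation}\label{beta}
(C_{t(e_n+x)}-C_{te_n})f=\beta(x)\quad\text{for all }t\ne0.
\end{equation}
Multiplying the last coordinate by $t$, we get
$$\act t\beta(x)=(C_{te_n+x}-C_{te_n})f=\beta(x/t).$$
As $\beta$ is additive, this implies $\beta(x)\in M_n^-$. By \eqref{beta}, both $(C_p-C_{p_ne_n})f$ and $(C_q-C_{q_ne_n})f$ lie in $M_n^-$.
\end{proof}

For $t\ne0$, the operator $L_t=C_{te_n}-C_{e_n}$ commutes with the action of $\operatorname{GL}(n-1)$. It thus induces an $R$-linear map $M_{n-1}\to M_n$, which sends $M_{n-1}^\pm$ into $M_n^\pm$. For non-zero $a_1,\dots,a_n$, define
$$X(a_1,\dots,a_n)=\sum_{k\in\{0,1\}^n}(-1)^{n-k_1-\dots-k_n}\Delta(a_1^{k_1}e_1,\dots,a_n^{k_n}e_n).$$
The functions $X(a)$ lie in $\cD^1$ and generate it, and
$$X(a_1,\dots,a_n)=L_{a_n}X(a_1,\dots,a_{n-1}).$$
So $X(a_1,\dots,a_n)\in\cD^n$. Note that $(-1)^nX(-1,\dots,-1)$ is the indicator function of the standard cross-polytope.

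\begin{lemma}\label{le:gen}
For $n\ge1$, the group $M_n$ is generated by $M_n^-$ and the elements $X(a_1,\dots,a_n)$.
\end{lemma}

\begin{proof}
We use induction, the case $n=1$ being clear. Let $n\ge2$ and let $T=[v_0,\dots,v_n]$ be an admissible simplex. Any $n$ of its vertices are linearly independent. Two of the barycentric coordinates of the origin, say $\lambda_{n-1}$ and $\lambda_n$, have the same sign. After a rotation, $v_0,\dots,v_{n-2}$ span $\R^{n-1}$. Then
$$w=\frac{\lambda_{n-1}v_{n-1}+\lambda_nv_n}{\lambda_{n-1}+\lambda_n}$$
is an inner point of $[v_{n-1},v_n]$ and lies in $\R^{n-1}$. The simplex $B=[v_0,\dots,v_{n-2},w]$ is admissible in $\R^{n-1}$, since the origin has coordinates $\lambda_0,\dots,\lambda_{n-2},\lambda_{n-1}+\lambda_n$ with respect to it. Moreover,
$$\one_T=\pm(C_{v_n}-C_{v_{n-1}})\one_B.$$
By Lemma~\ref{le:shear}, $M_n$ is generated by $M_n^-$ and the groups $L_tM_{n-1}$. The induction hypothesis finishes the proof.
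\end{proof}

Multiplying one coordinate by $a$, or interchanging two coordinates, yields the following relations in $M_n$:
\begin{align}
X(\dots,ab,\dots)&=X(\dots,a,\dots)+\act aX(\dots,b,\dots),\label{r1}\\
X(\dots,a,\dots,b,\dots)&=-\act{-1}X(\dots,b,\dots,a,\dots).\label{r2}
\end{align}
Since $X(\dots,1,\dots)=0$ and $ab=ba$, relation \eqref{r1} implies
\begin{align}
X(\dots,a,\dots)&=-\act aX(\dots,1/a,\dots),\label{r3}\\
(\act a-1)X(\dots,b,\dots)&=(\act b-1)X(\dots,a,\dots).\label{r4}
\end{align}
One more relation comes from triangles. It is the source of the group $K_n$.

\begin{lemma}\label{le:stein}
If $a_i+a_j=1$ for some $i\ne j$, then $X(a_1,\dots,a_n)\in M_n^++M_n^-$.
\end{lemma}

\begin{proof}
Using \eqref{r2} and the maps $L_t$, it suffices to treat $X(1-b,b)\in M_2$ for $b\ne0,1$. For $b\in\R$, put $p_b=e_1+be_2$ and
$$\theta(b)=\sgn(b)\one_{[e_2,e_1,p_b]}=\Delta(e_2,e_1)+\Delta(e_1,p_b)+\Delta(p_b,e_2).$$
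The triangle is admissible for $b\ne0$, so $\theta(b)\in\cD^2$. The shear that fixes $e_2$ and maps $e_1$ to $p_b$ takes $\theta(c)$ to $\theta(b+c)-\theta(b)$. Hence $\theta:\R\to M_2$ is additive.

Multiplying the second coordinate by $t$, we find that $\act t\theta(b)-\theta(tb)$ is the class of
$$\Delta(te_2,e_1)-\Delta(e_2,e_1)-\Delta(te_2,p_{tb})+\Delta(e_2,p_{tb}).$$
Interchanging the two coordinates turns this into $(C_{e_2}-C_{e_2+tbe_1})X(t)$, which lies in $M_2^-$ by Lemma~\ref{le:shear}. So $\act t\theta(b)\equiv\theta(tb)$ modulo $M_2^-$. By additivity, $r\theta(b)\in M_2^-$ for all $r\in\ker\varepsilon_+$. In particular, $(1-\rho)\theta(b)\in M_2^-$. Since $\rho M_2^-=0$, we also get $\rho\,\theta(b)\in M_2^+$. Thus $\theta(b)\in M_2^++M_2^-$.

For $b\ne0,1$, the point $w=e_1/(1-b)$ lies on the line through $p_b$ and $e_2$. Hence $\Delta(p_b,e_2)=\Delta(w,e_2)-\Delta(w,p_b)$, and Lemma~\ref{le:shear} gives
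$$\theta(b)=(C_{e_2}-C_{p_b})X\Big(\frac1{1-b}\Big)\equiv-X\Big(\frac1{1-b},b\Big)\pmod{M_2^-}.$$
Now apply \eqref{r3}.
\end{proof}

Let $\overline M_n=M_n/(M_n^++M_n^-)$. By \eqref{vanish}, $V_0$ and $\kappa$ are defined on $\overline M_n$.

\begin{lemma}\label{le:quot}
For $t>0$, the element $\act t$ acts trivially on $\overline M_n$. The map $(V_0,\kappa):\overline M_n\to\Z\oplus K_n$ is an isomorphism.
\end{lemma}

\begin{proof}
We compute in $\overline M_n$ and display only two entries of $X$. Their positions are arbitrary, and the other entries are fixed. By Lemma~\ref{le:stein} and \eqref{r3}, both $X(a,1-a)$ and $X(a,1-1/a)$ vanish for $a\ne0,1$. As $1-a=(-a)(1-1/a)$, relation \eqref{r1} yields
\begin{equation}\label{r5}
X(a,-a)=0.
\end{equation}
This also holds for $a=1$.

By \eqref{r4}, the element $z=(\act c-1)X(a,b)$ is symmetric in $a,b,c$. So \eqref{r2} gives $\act{-1}z=-z$. By \eqref{r4} and \eqref{r5},
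$$(\act{-c}-1)z=(\act a-1)(\act b-1)X(c,-c)=0.$$
Together these equations give $(\act c+1)z=0$, that is, $(\act{c^2}-1)X(a,b)=0$. By Lemma~\ref{le:gen}, the first assertion follows. Consequently,
\begin{equation}\label{r6}
X(\dots,ab,\dots)=X(\dots,a,\dots)+X(\dots,b,\dots)\quad\text{for }a>0.
\end{equation}

Let $c>0$. From \eqref{r4} and \eqref{r1} we obtain
\begin{align*}
(\act{-1}-1)X(c,-1)&=(\act c-1)X(-1,-1)=0,\\
(\act{-1}+1)X(c,-1)&=X(c,1)=0.
\end{align*}
Thus $X(c^2,-1)=2X(c,-1)=0$. So $X$ vanishes if one entry is positive and another is $-1$. In particular, $X(a,a)=X(a,-a)-X(a,-1)=0$ for $a>0$.

We have now verified all defining relations of $K_n$. Hence there is a homomorphism $\sigma:\Z\oplus K_n\to\overline M_n$ with
$$\sigma(1,0)=(-1)^nX(-1,\dots,-1),\qquad\sigma(0,\{a_1,\dots,a_n\})=X(a_1,\dots,a_n)$$
for $a_1,\dots,a_n>0$. Splitting each negative entry $a=|a|\cdot(-1)$ by \eqref{r6} and using Lemma~\ref{le:gen}, we see that $\sigma$ is surjective. By \eqref{kdelta}, $\kappa(X(a_1,\dots,a_n))=\{a_1,\dots,a_n\}$ for all non-zero entries. If all entries are positive, the function $X(a_1,\dots,a_n)$ vanishes near the origin. Therefore $(V_0,\kappa)\circ\sigma$ is the identity, and both maps are isomorphisms.
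\end{proof}

\begin{lemma}\label{le:vol}
The maps $V_n:M_n^+\to\R$ and $V_n^*:M_n^-\to\R$ are isomorphisms.
\end{lemma}

\begin{proof}
Let $\omega=\rho\,(\act2-1)$. By Lemma~\ref{le:quot},
$$\omega M_n\subseteq\rho\,(M_n^++M_n^-)=M_n^+.$$
Moreover, $\omega$ is the identity on $M_n^+$ and zero on $M_n^-$. By Lemma~\ref{le:gen}, the elements $\omega X(a_1,\dots,a_n)$ generate $M_n^+$. In this real vector space, \eqref{r4} with $b=-1$ reads
$$\omega X(\dots,a,\dots)=\frac{1-a}2\,\omega X(\dots,-1,\dots).$$
So $M_n^+$ is spanned by $\omega X(-1,\dots,-1)$. The functional $V_n$ is linear on $M_n^+$ and takes the value $(-2)^n/n!\ne0$ at this vector. This proves the first claim.

Polarity induces an involution of $M_n$ with $(\act tz)^*=\act{1/t}z^*$. It interchanges $M_n^+$ with $M_n^-$ and $V_n$ with $V_n^*$, which proves the second claim.
\end{proof}

By \eqref{vanish} and Lemma~\ref{le:vol}, the map in \eqref{iso} restricts to an isomorphism from $M_n^++M_n^-$ onto $0\oplus\R\oplus\R\oplus0$. By Lemma~\ref{le:quot}, it induces an isomorphism of the quotients. This proves \eqref{iso} and Theorem~\ref{th:1}.

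\section{Proof of Theorem \ref{th:2}}

By \eqref{iso}, the three equations hold precisely when $\one_P$ and $\one_Q$ have the same class in $M_n$. This is the case if $P$ and $Q$ are equidecomposable, since indicator functions of admissible polytopes lie in $\cD^n$. For the converse we need a cancellation law.

Call an admissible polytope that does not contain the origin a {\em piece}. Let $\cE$ be the group generated by the indicator functions of pieces, and let $\cE_+$ be the set of its non-negative elements. Cutting along all facet hyperplanes involved shows three things:
\begin{itemize}
\item $\cE$ consists of the functions in $\cD^n$ that vanish near the origin;
\item every element of $\cE_+$ is a sum of indicator functions of pieces;
\item any two such sums for the same function have a common refinement.
\end{itemize}
For $f,f'\in\cE_+$, write $f\sim f'$ if $f=\sum\one_{Y_i}$ and $f'=\sum\one_{g_iY_i}$ with pieces $Y_i$ and $g_i\in\sln$. Passing to common refinements shows that $\sim$ is an equivalence relation. It is compatible with sums and preserves $V_n$. In the same way, if $f_1+f_2\sim f_1'+f_2'$, then there are $h_{ij}\in\cE_+$ with
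\begin{equation}\label{refine}
f_i=h_{i1}+h_{i2},\qquad f_j'\sim h_{1j}+h_{2j}\qquad(i,j=1,2).
\end{equation}

\begin{lemma}\label{le:cancel}
Let $f,f'\in\cE_+$ with $f\ne0$, and let $Y$ be a piece. If $f+\one_Y\sim f'+\one_Y$, then $f\sim f'$.
\end{lemma}

\begin{proof}
Choose a piece $Z$ with $\one_Z\le f$. The sets $Y$ and $Z$ are compact and avoid the origin. So there is $\Lambda\ge1$ such that any point of $Y$ is mapped to any point of $Z$ by an element of $\sln$ of norm at most $\Lambda$. Put $c=(2\Lambda\sqrt n)^{-n}$.

We claim the following. If $Y'\subseteq Y$ and $Z'\subseteq Z$ are finite unions of pieces with $V_n(Y')<c\,V_n(Z')$, then $\one_{Z'}\sim\one_{Y'}+h$ for some $h\in\cE_+$. Indeed, cut $Y'$ by a cubical grid of mesh $\eta$ whose hyperplanes avoid the origin. As $\eta\to0$, it meets $(V_n(Y')+o(1))\eta^{-n}$ cubes, while $Z'$ contains $(c\,V_n(Z')+o(1))\eta^{-n}$ non-overlapping balls of radius $\Lambda\sqrt n\,\eta$. For small $\eta$, the part of $Y'$ in each cube can therefore be mapped into a ball of its own, by sending one of its points to the centre.

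We may cut $Y$ into smaller pieces and cancel these one at a time, keeping $Z$ and $c$ fixed. So assume that $V_n(Y)<c\,V_n(Z)/2$. By \eqref{refine},
$$f=h_{11}+h_{12},\quad\one_Y=h_{21}+h_{22},\quad f'\sim h_{11}+h_{21},\quad\one_Y\sim h_{12}+h_{22}.$$
Here $h_{22}\le\one_Y$. The function $\min(h_{11},\one_Z)\ge\one_Z-h_{12}$ has integral at least $V_n(Z)-V_n(Y)>V_n(Z)/2$. By the claim, $h_{11}\sim h_{22}+h$ for some $h\in\cE_+$. Thus
$$f\sim h+h_{22}+h_{12}\sim h+\one_Y=h+h_{22}+h_{21}\sim f',$$
as required.
\end{proof}

Now let $\one_P$ and $\one_Q$ have the same class in $M_n$. Let $\cE'$ be the subgroup of $\cE$ generated by all $\one_{gY}-\one_Y$ with $Y$ a piece and $g\in\sln$. For fixed $B\in\Po$, the map $g\mapsto\one_{gB}-\one_B$ induces a homomorphism $\sln\to\cE/\cE'$, because
$$\one_{gg'B}-\one_B=g\cdot(\one_{g'B}-\one_B)+(\one_{gB}-\one_B).$$
As $\sln$ equals its commutator subgroup, this homomorphism is trivial. Hence $\one_P-\one_Q\in\cE'$. The negative of a generator of $\cE'$ is again a generator, so
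$$\one_P+\sum_j\one_{Y_j}=\one_Q+\sum_j\one_{g_jY_j}$$
with pieces $Y_j$ and $g_j\in\sln$. Choose $B\in\Po$ in the interior of $P\cap Q$ and subtract $\one_B$ from both sides. Repeated use of Lemma~\ref{le:cancel} gives $\one_P-\one_B\sim\one_Q-\one_B$. Since these are indicator functions, the pieces on each side do not overlap. Together with $B$, they form the required dissections.

\section{Proofs of the Corollaries}

Recall that $\kappa(gP)=\sgn(\det g)\,\kappa(P)$ for $P\in\Po$. So the maps listed in Corollaries~\ref{co:a} and \ref{co:b} have the stated invariance. In what follows, $\Psi$ is written as in Theorem~\ref{th:1}.

To prove Corollary~\ref{co:a}, apply a map of determinant $2$. Uniqueness in Theorem~\ref{th:1} gives $\psi(2x)=\psi(x)$ and $\phi(x/2)=\phi(x)$, so $\psi=\phi=0$. The determinant in \eqref{deriv} turns products in each entry into sums, and it has two proportional columns if $a_i=a_j$ or $a_i+a_j=1$. So it defines a homomorphism on $K_n$. Let $a_1,\dots,a_n>0$ be algebraically independent over $\mathbb Q$. The partial derivatives of the field $\mathbb Q(a_1,\dots,a_n)$ extend to derivations $D_1,\dots,D_n$ of $\R$. By \eqref{cross}, the valuation $\chi\circ\kappa$ takes the value $1/(a_1\cdots a_n)$ on $Q(a,(1,\dots,1))$ and vanishes on $Q(a,a)$.

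To prove Corollary~\ref{co:b}, apply a reflection. Uniqueness gives $2\chi=0$. Since $\{a_1,a_2,\dots,a_n\}=2\{\sqrt{a_1},a_2,\dots,a_n\}$, it follows that $\chi=0$.

To prove Corollary~\ref{co:c}, note that $\kappa$ vanishes on $Q(a,a)$ and that the product of $V_n$ and $V_n^*$ equals $\gamma=4^n/n!$ there. Hence $F(t)=\psi(t)+\phi(\gamma/t)$ is measurable on $(0,\infty)$, and so is $2F(2t)-F(t)=3\psi(t)$. Thus $\psi$ and $\phi$ are measurable additive functions and therefore linear. By \eqref{cross}, the function
$$(x_1,\dots,x_n)\mapsto\chi\{e^{x_1},\dots,e^{x_n}\}$$
is now Borel measurable. It is additive in each variable, so it is a multiple of $x_1\cdots x_n$. It vanishes for $x_1=x_2$, and hence $\chi=0$.

\begin{thebibliography}{99}

\bibitem{Groemer}
H.~Groemer, \emph{On the extension of additive functionals on classes of convex sets}, Pacific J. Math. \textbf{75} (1978), 397--410.

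\bibitem{HP1}
C.~Haberl and L.~Parapatits, \emph{The centro-affine Hadwiger theorem}, J. Amer. Math. Soc. \textbf{27} (2014), 685--705.

\bibitem{HP2}
C.~Haberl and L.~Parapatits, \emph{Moments and valuations}, Amer. J. Math. \textbf{138} (2016), 1575--1603.

\bibitem{HT}
K.~Hutchinson and L.~Tao, \emph{Homology stability for the special linear group of a field and Milnor--Witt $K$-theory}, Doc. Math., Extra Volume Suslin (2010), 267--315.

\bibitem{L02}
M.~Ludwig, \emph{Valuations on polytopes containing the origin in their interiors}, Adv. Math. \textbf{170} (2002), 239--256.

\bibitem{Lsurvey}
M.~Ludwig, \emph{Geometric valuation theory}, Proceedings of the 8th European Congress of Mathematics, EMS Press, 2023; arXiv:2111.09024.

\bibitem{LRmoves}
M.~Ludwig and M.~Reitzner, \emph{Elementary moves on triangulations}, Discrete Comput. Geom. \textbf{35} (2006), 527--536.

\bibitem{LR}
M.~Ludwig and M.~Reitzner, \emph{$\sln$ invariant valuations on polytopes}, Discrete Comput. Geom. \textbf{57} (2017), 571--581.

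\bibitem{Milnor}
J.~Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. \textbf{9} (1970), 318--344.

\bibitem{Sah}
C.-H.~Sah, \emph{Hilbert's third problem: scissors congruence}, Pitman, 1979.

\bibitem{Schl}
M.~Schlichting, \emph{Euler class groups, and the homology of elementary and special linear groups}, Adv. Math. \textbf{320} (2017), 1--81.

\bibitem{Suslin}
A.~A.~Suslin, \emph{Homology of $\operatorname{GL}_n$, characteristic classes and Milnor $K$-theory}, Lecture Notes in Math. \textbf{1046}, Springer, 1984, 357--375.

\bibitem{ZC}
C.~Zeng and X.~Cheng, \emph{$\sln$-covariant symmetric tensor valuations on polytopes}, arXiv:2610.22114.

\bibitem{ZM}
C.~Zeng and D.~Ma, \emph{$\sln$ covariant vector valuations on polytopes}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8999--9023.

\end{thebibliography}

\end{document}
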